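# Modular functors in dimension $n$ and field theories in dimension $n+1$

Claude

*Autonomous unpublished manuscript*

## Introduction

*Motivation and background.* Tillmann [17] defined a modular functor as a monoidal functor from the 2-category of circles, surfaces and mapping classes to the 2-category of linear categories. She showed that finiteness and semi-simplicity follow from this definition. The interest of the notion lies in its relation, due to Kontsevich [7] and Walker [18], to topological field theories (TFTs) in one dimension higher.

The same definition can be made for manifolds of any dimension $n$, and the result is also called a categorified TFT. Does it always give a TFT in dimension $n+1$? For $n=3$ this is the expectation behind the programme of Crane and Frenkel [2]. A version of the question appears in physics, where one asks whether a topological phase given on spatial manifolds extends to arbitrary space-times [4] [6]. The difficulty is that a modular functor provides maps only for diffeomorphisms, whereas a TFT needs a map for every surgery. The definition does not even say that reversing the orientation gives the dual vector space.

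For $n=2$ the classical treatments add axioms of duality and rigidity; see the discussion in [1]. Etingof and Penneys [3] proved that rigidity is automatic. Together with the extended Reshetikhin–Turaev construction [1] [10], this settles the question for surfaces. In higher dimensions, TFTs have been built one handle at a time by Lurie [11] and Walker [19]; see also [20] and the work of Reutter and Walker described in [5]. These constructions start from a theory defined all the way down to points, and they assume a non-degeneracy or positivity condition on handles. For an arbitrary categorified TFT, Haïoun [5] found the relations that the handle maps must satisfy, and proved that they are determined by the 0-handle if they exist. We prove that they exist.

*Results.* Let $Z$ be a modular functor of dimension $n\ge 2$ over an algebraically closed field of any characteristic. Our main result, Theorem 4.4, states that *$Z$ extends to an $(n+1)$-dimensional TFT with corners if and only if*
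$$\dim Z(S^n)=\dim \operatorname{End} Z(D^n).$$
When the object $Z(D^n)$ is simple, this says only that $Z(S^n)\neq 0$, which is the non-triviality assumption of [17, §5.2]. The extension is then unique up to an Euler characteristic factor. We assume no duality, rigidity or unitarity, and no data in higher codimension.

It follows that orientation reversal is duality, that the trace of a mapping class depends only on its mapping torus, and that pseudo-isotopic diffeomorphisms act in the same way. Every 3-dimensional modular functor satisfying the condition defines invariants of smooth 4-manifolds. In odd dimensions, unitarity of the modular functor implies unitarity of a suitable extension.

The proof uses a projector attached to each framed sphere, which selects the states for which the sphere behaves like a trivial one. The main point is that the projectors of two spheres meeting once have non-zero product. If this failed, a quantity that grows at most exponentially under $g$-fold connected sum would be at least $g!$.

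The idea of playing $g!$ against exponential growth comes from [3]. Our Propositions 3.1 and 3.2 are geometric counterparts of the results there on nilpotent endomorphisms and on rigidity. The role of products of spheres in semi-simple TFTs goes back to [14] [15].

*Final remarks.* The condition on the sphere can fail: the string-net modular functor of a non-spherical pivotal fusion category vanishes on $S^2$ [12]. The theorem is new for $n\geq 3$; we include $n=2$ because it takes only one more paragraph. We treat oriented theories without anomaly. Our counting arguments use semi-simplicity, and do not apply to the derived version of the question raised in [13].

*Contents.*

1. Modular functors in dimension $n$
2. Vacuum projectors
3. Spheres that meet once
4. The extension theorem
5. Orientation, mapping classes, and unitarity

Appendix: Framed spheres

References

## 1. Modular functors in dimension $n$

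We give the definition and describe the operators that a modular functor attaches to submanifolds. Throughout, $k$ is an algebraically closed field and $n\ge2$. Manifolds are smooth, compact and oriented, and $\overline M$ is $M$ with the opposite orientation.

### 1.1. Two cobordism 2-categories

Let $\mathcal S_n$ be the symmetric monoidal bicategory of closed $(n-1)$-manifolds, $n$-dimensional cobordisms, and isotopy classes of diffeomorphisms relative to the boundary. Let $\mathcal S_n^+$ have the same objects and 1-morphisms, and as 2-morphisms the diffeomorphism classes of $(n+1)$-dimensional cobordisms with corners. Mapping cylinders define a functor $\mathcal S_n\to\mathcal S_n^+$. We use the models of [5, §2].

**Definition 1.1.** An *$n$-dimensional modular functor* is a symmetric monoidal functor $Z$ from $\mathcal S_n$ to the bicategory of additive, idempotent complete $k$-linear categories. An *extension* of $Z$ is a symmetric monoidal functor $Z^+$ on $\mathcal S_n^+$ which restricts to $Z$.

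Every category $Z(\Sigma)$ is semi-simple, with finitely many simple objects and finite dimensional morphism spaces. This is [17, Theorem 2.5], whose proof uses only that $\Sigma$ has a dual; see [1, Appendix A].

Bent cylinders identify $Z(\overline\Sigma\sqcup\Sigma')$ with the category of linear functors $Z(\Sigma)\to Z(\Sigma')$. We may therefore regard $Z(M)$ either as a functor or as an object of $Z(\partial M)$. For closed $M$ it is a finite dimensional vector space. The simple objects in the category of functors from $Z(\Sigma)$ to vector spaces are the functors $\operatorname{Hom}(X,-)$ with $X$ simple.

### 1.2. Local operators

For an $n$-manifold $M$ put $E(M)=\operatorname{End}Z(M)$. This is a semi-simple algebra. An orientation preserving embedding of an $n$-manifold $U$ in the interior of $M$ writes $M$ as a composite $W\circ U$. Applying the functor $Z(W)$ gives a unital homomorphism
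$$E(U)\longrightarrow E(M).$$
These homomorphisms are compatible with composition of embeddings. By the isotopy extension theorem they depend only on the isotopy class of the embedding. Disjoint embeddings have commuting images.

If $U$ is $D^n$, or $S^p\times D^q$ with $q\geq1$, then $U$ has two disjoint self-embeddings isotopic to the identity. Hence $E(U)$ is commutative, and so is a product of copies of $k$.

**Definition 1.2.** We call $Z$ *connected* if $E(D^n)=k$, and *non-degenerate* if $\dim Z(S^n)=\dim E(D^n)$.

As for ordinary TFTs [16], a modular functor splits into connected ones. Let $\pi_1,\dots,\pi_s$ be the primitive idempotents of $E(D^n)$. Place $\pi_\nu$ in a disc in every component of a cobordism $M$, and let $Z_\nu(M)$ be the image of the resulting idempotent. Let $Z_\nu(\Sigma)\subset Z(\Sigma)$ be the full subcategory on which this idempotent, for $M=\Sigma\times I$, is the identity.

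By A.1 the positions of the discs are irrelevant, and two copies of $\pi_\nu$ in one component have the same effect as one. The construction is therefore compatible with gluing, diffeomorphisms and disjoint union, and $Z_\nu$ is a connected modular functor. The space $Z_\nu(S^n)$ is the value of a simple functor on a simple object, so it has dimension at most one. Thus $Z$ is non-degenerate if and only if $Z_\nu(S^n)\ne0$ for all $\nu$.

## 2. Vacuum projectors

From here until Theorem 4.4, $Z$ is connected and non-degenerate, so that $Z(S^n)$ is a line. We record two growth estimates and define the projectors from which the handle maps will be built.

### 2.1. The category of the sphere

Put $\mathcal A=Z(S^{n-1})$ and $\mathbf 1=Z(D^n)$. A disc with two holes defines a product $\star$ on $\mathcal A$, which is associative with unit $\mathbf 1$ up to natural isomorphism. We also write $\star$ for the corresponding operation on manifolds with boundary $S^{n-1}$. For a closed connected manifold $M$, let $M^\circ$ be the complement of an open disc.

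**Lemma 2.1.** *There is an isomorphism $Z(M)\simeq\operatorname{Hom}(\mathbf 1,Z(M^\circ))$ compatible with the action of $E(M^\circ)$. If $X,Y\in\mathcal A$ are non-zero, so is $X\star Y$.*

*Proof.* The functor of the cap $S^{n-1}\to\emptyset$ is simple because $Z$ is connected. It is non-zero on $\mathbf 1$, so it is $\operatorname{Hom}(\mathbf 1,-)$. This proves the first claim.

Capping the outer boundary of the disc with two holes gives a bent cylinder. The pairing $\operatorname{Hom}(\mathbf 1,-\star-)$ is therefore non-degenerate, and $\mathbf 1$ is a summand of $X'\star X$ for some $X'$. Then $Y$ is a summand of $X'\star X\star Y$. ◇

**Lemma 2.2.** *Each of the following is at most $C^g$, for a constant $C$ independent of $g\geq 1$:*

1. *the length of $X^{\star g}$, for a fixed $X\in\mathcal A$;*
2. *the number of simple objects of $Z(\#^g\Sigma)$, for a fixed closed connected $(n-1)$-manifold $\Sigma$.*

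*Proof.* For any bilinear functor $F$ between our categories there is a constant $c$ with
$$\operatorname{length}F(X,Y)\le c\cdot\operatorname{length}X\cdot\operatorname{length}Y.$$
This gives (1).

For a closed $(n-1)$-manifold $Y$, the bent cylinder defines the object $\bigoplus X^\vee\otimes X$. Here $X$ runs over the simple objects of $Z(Y)$, and $X^\vee$ corresponds to $\operatorname{Hom}(X,-)$. Closing it up shows that the number of simple objects is $\dim Z(Y\times S^1)$; compare [17, Corollary 4.3]. The manifold $(\#^g\Sigma)\times S^1$ is obtained from $g$ copies of $\Sigma^\circ\times S^1$ by $g-1$ applications of a fixed cobordism with two inputs, followed by a fixed cap. The same estimate now gives (2). ◇

### 2.2. The projector of a framed sphere

Let $p+q=n$. For either orientation, the inclusion
$$S^p\times D^q\subset\partial(D^{p+1}\times D^q)=S^n$$
defines a character $E(S^p\times D^q)\to E(S^n)=k$. Exactly one primitive idempotent is sent to $1$. We call it the *vacuum projector*, and denote its image by $v(S^p\times D^q)$. This is a simple summand of $Z(S^p\times D^q)$. For $p=0$ and $p=n$ the algebra is $k$ and the projector is the identity.

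A *framed $p$-sphere* in $M$ is an embedding $x:S^p\times D^q\to M$. We give its source the induced orientation, and let
$$e(x)\in E(M)$$
be the image of the vacuum projector. Statements about intersections of framed spheres refer to their cores, the normal discs being shrunk as necessary. "Meeting once" means meeting transversally in exactly one point.

The idempotent $e(x)$ is invariant under isotopy. It is also invariant under reparametrization by $O(p+1)\times O(q)$, since this group acts on the pair $(S^n,S^p\times D^q)$. Call $x$ *trivial* if it is the standard framed sphere in some disc in $M$. As $E(D^n)\to E(S^n)$ is an isomorphism,
$$e(x)=1\quad\text{if $x$ is trivial.}\tag{2.1}$$

### 2.3. Vacuum maps

For $0\le j\le n+1$ put
$$A_j=S^{j-1}\times D^{n+1-j},\qquad B_j=D^j\times S^{n-j},$$
oriented so that they have the same boundary $\Sigma_j$. Attaching a $j$-handle replaces $A_j$ by $B_j$. Both $v(A_j)$ and $v(B_j)$ are simple objects of $Z(\Sigma_j)$, where we set $v(\emptyset)=k$. We want to prove
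$$v(A_j)\simeq v(B_j).\tag{$V_j$}$$
This is clear for $j=0$ and $j=n+1$. Exchanging the two factors, and composing with a reflection if the orientation requires it, shows that $(V_j)$ is equivalent to $(V_{n+1-j})$.

**Lemma 2.3.** *Let $p+q=n$ with $q\geq1$, and let $a$ be the framed sphere $S^p\times D^q_+$ in $S^p\times S^q$. Then $(V_{p+1})$ holds if and only if $e(a)$ is non-zero on $Z(S^p\times S^q)$. In particular $(V_1)$ and $(V_n)$ hold.*

*Proof.* Write $A=A_{p+1}$ and $B=B_{p+1}$. Regard $\overline A$ as a cobordism from $\Sigma_{p+1}$ to $\emptyset$. Its vacuum summand is a simple functor $\operatorname{Hom}(X,-)$.

Both vacuum projectors act as the identity on $Z(\overline A\cup B)=Z(S^n)$. Hence $\operatorname{Hom}(X,v(B))\ne0$, and $X\simeq v(B)$.

In $\overline A\cup A=S^p\times S^q$ the two framed spheres are isotopic up to a reflection, so both projectors equal $e(a)$. The image of $e(a)$ is therefore $\operatorname{Hom}(v(B),v(A))$. This proves the criterion. For $p=0$ it is satisfied because $e(a)=1$. ◇

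When $(V_j)$ holds, a *vacuum map* is a composite
$$h_j:\ Z(A_j)\longrightarrow v(A_j)\overset{\simeq}{\longrightarrow}v(B_j)\longrightarrow Z(B_j).$$
It is unique up to a non-zero scalar.

Let $M'$ be obtained from $M$ by surgery on $x:A_j\to M$, and let $x':B_j\to M'$ be the *complementary* framed sphere. Applying the functor of the complement of $x$ to $h_j$ gives a map $h_j(x):Z(M)\to Z(M')$. By construction,
$$h_j(x)\text{ vanishes on }\ker e(x)\text{ and maps }\operatorname{im}e(x)\text{ isomorphically onto }\operatorname{im}e(x').\tag{2.2}$$

## 3. Spheres that meet once

This section contains the two counting arguments. Together they prove $(V_j)$ by induction on $j$.

Let $p,q\geq1$ with $p+q=n$. The manifold $P=P_{p,q}=(S^p\times S^q)^\circ$ contains the framed spheres $a=S^p\times D^q_+$ and $b=D^p_+\times S^q$. We write
$$H=Z(P)\in\mathcal A,\qquad e=e(a),\qquad f=e(b).$$
By A.2, a relation between $e$ and $f$ in $E(P)$ also holds for the projectors of any framed $p$-sphere and $q$-sphere that meet once in any $n$-manifold.

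### 3.1. One projector

**Proposition 3.1.** *If $q\geq2$ and $Z(S^p\times S^q)\ne0$, then $e\ne0$ in $E(P)$.*

*Proof.* Suppose $e=0$. Then $e(x)=0$ for every framed $p$-sphere $x$ that meets some framed $q$-sphere once.

Let $\Sigma=S^p\times S^{q-1}$. Inside $I\times\Sigma^\circ$ lies the framed $(q-1)$-sphere
$$c=J\times D^p_+\times S^{q-1},$$
where $J$ is a closed interval in the interior of $I$.

Take $g$ disjoint standard tubes $I\times D^{n-1}$ in $D^n$, each with a left end and a right end on $S^{n-1}$. Replace every tube by $I\times\Sigma^\circ$. The result $W$ is a boundary connected sum of $g$ copies of $I\times\Sigma^\circ$, and its boundary is
$$Y=\#^g(\Sigma\,\#\,\overline\Sigma).$$
Let $W'$ be obtained from $W$ by surgery on the sphere $c$ in each tube, and let $x_1,\dots,x_g$ be the complementary framed $p$-spheres. Let $X\in Z(Y)$ be the image of $e(x_1)\cdots e(x_g)$ on $Z(W')$.

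For each permutation $\sigma$ of $g$ letters, use A.1 to choose a diffeomorphism of $S^{n-1}$ which fixes the left ends and permutes the right ends by $\sigma$, respecting their parametrizations. It induces a diffeomorphism $\phi_\sigma$ of $Y$. Define an object of $Z(Y)$ and a functor on $Z(Y)$ by
$$X_\sigma=Z(\phi_\sigma)X,\qquad \Phi_\tau=Z(\overline W)\circ Z(\phi_\tau^{-1}).$$
Then $\Phi_\tau(X_\sigma)$ is the image of $e(x_1)\cdots e(x_g)$ on $Z(N_{\sigma,\tau})$, where $N_{\sigma,\tau}$ is the union of $W'$ and $\overline W$ along $\phi_\tau^{-1}\phi_\sigma$. We claim that
$$\Phi_\tau(X_\sigma)\neq0\iff\sigma=\tau.\tag{3.1}$$

Let $\sigma\ne\tau$. Before the surgeries, the tubes of $W$ and $\overline W$ join to form one copy of $S^1\times\Sigma^\circ$ for each cycle of $\tau^{-1}\sigma$. Some copy contains at least two of the spheres $c$. Choose two consecutive ones, with complementary spheres $x_i$ and $x_l$, and let $K\subset S^1$ be the arc between their intervals $J$.

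After surgery, each end of $K\times D^p_+\times S^{q-1}$ is filled by a copy of $D^p_+\times D^q$, one in the image of $x_i$ and one in the image of $x_l$. The union is a framed $q$-sphere, and it meets $x_i$ once. Hence $e(x_i)=0$, and $\Phi_\tau(X_\sigma)=0$.

Now let $\sigma=\tau$. Then $N_{\sigma,\sigma}$ is a connected sum of $g$ copies of the manifold $N$ obtained from the double $\partial(I^2\times\Sigma^\circ)$ by surgery on $c$. We have
$$I^2\times\Sigma^\circ=(I^2\times S^p\times D^{q-1}_+)\ \cup\ (I^2\times D^p_+\times D^{q-1}_-).$$
The second piece is a $(q-1)$-handle, whose belt sphere $\partial(I^2\times D^p_+)\times\{0\}$ meets $c$ once. A $q$-handle attached along $c$ cancels it. So
$$N\cong\partial(S^p\times D^{q+1})=S^p\times S^q.$$
Since $c$ meets a framed sphere once, A.2 and A.3 also show that its complementary sphere is trivial. By (2.1), all the $e(x_i)$ act as the identity on $Z(N_{\sigma,\sigma})$. Therefore
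$$\Phi_\sigma(X_\sigma)\simeq Z\big(\#^g(S^p\times S^q)\big)\simeq\operatorname{Hom}(\mathbf 1,H^{\star g}).$$
This is non-zero, because $\mathbf 1$ is a summand of $H$ by hypothesis. We have proved (3.1).

The integer matrix $\big(\dim\Phi_\tau(X_\sigma)\big)$ thus has rank $g!$. It factors through the free abelian group on the simple objects of $Z(Y)$, so there are at least $g!$ of these. For large $g$ this contradicts Lemma 2.2(2). ◇

### 3.2. The product of two projectors

**Proposition 3.2.** *If $e$ and $f$ are non-zero in $E(P)$, then so are $ef$ and $fe$.*

*Proof.* The statement is symmetric in the two spheres, so we may take $p\le q$. Suppose that $ef=0$ or $fe=0$. Assume first that $n\geq3$, so that $q\geq2$.

We begin with $Q=P_1\star P_2$, where $P_i$ is a copy of $P$ with spheres $a_i,b_i$. Let $\beta$ be a tube sum (A.4) of $b_2$ and a parallel copy of $b_1$, with the tube disjoint from $a_2$ and $b_1$. Give $\beta$ any framing. It meets $a_2$ once, so $a_2$ and $\beta$ span a copy $P'$ of $P$ disjoint from $b_1$.

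By A.3, replacing $P'$ by a disc is the same as surgery on $a_2$, and so is replacing $P_2$ by a disc. Thus $Q$ is obtained from a copy of $P_1$, containing the given sphere $b_1$, by replacing a disc disjoint from $b_1$ with $P'$. An ambient isotopy fixed near $b_1$ moves $a_1$ off this disc. We obtain a framed $p$-sphere $\alpha$ in $Q$ which is disjoint from $P'$ and meets $b_1$ once.

The complement of $\alpha$ is connected. By A.1 there is therefore a diffeomorphism $Q\cong P\star P$ taking $\alpha$ to $a$ in the first factor and $\beta$ to $b$ in the second. So
$$\operatorname{im}\big(e(\alpha)e(\beta)\big)\simeq eH\star fH.$$

Now let $M=P^{\star2g}$, with factors $P_1,\dots,P_g,P'_1,\dots,P'_g$. For each permutation $\sigma$, use A.1 to identify $M$ with $Q^{\star g}$ so that the $i$-th copy of $Q$ has factors $P_i$ and $P'_{\sigma(i)}$. Let $\alpha_i^\sigma,\beta_i^\sigma$ be the spheres just constructed in this copy, and put
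$$\Pi_\sigma=\prod_{i=1}^g e(\alpha_i^\sigma)\,e(\beta_i^\sigma)\in E(M).$$
The $2g$ spheres are disjoint, so the factors commute. The image of the idempotent $\Pi_\sigma$ is $(eH\star fH)^{\star g}$, which is non-zero by Lemma 2.1.

Let $\sigma(i)\ne\tau(i)$. The sphere $\alpha_i^\sigma$ meets $b_i$ once and is disjoint from $P'_{\tau(i)}$. The sphere $\beta_i^\tau$ is isotopic to a tube sum of $b_i$ and $b'_{\tau(i)}$. As $p+1<n$, the arc guiding the tube can be moved off $\alpha_i^\sigma$. Once the tube is made thin, $\beta_i^\tau$ meets $\alpha_i^\sigma$ once.

If $ef=0$, it follows that
$$\Pi_\sigma\Pi_\tau=\Pi_\sigma\, e(\alpha_i^\sigma)\,e(\beta_i^\tau)\,\Pi_\tau=0.$$
If $fe=0$, we get $\Pi_\tau\Pi_\sigma=0$ in the same way. In either case the $\Pi_\sigma$ are $g!$ non-zero, pairwise orthogonal idempotents of $H^{\star2g}$. This contradicts Lemma 2.2(1).

For $n=2$ general position is not available, and we choose the curves directly. Realize $M=P^{\star g}$ as the double cover of a disc branched at $2g+1$ points $u_1,\dots,u_g,w_0,\dots,w_g$. We choose disjoint arcs from $u_i$ to $w_{\sigma(i)}$ recursively, with no branch point in their interiors. Given the first $i-1$ arcs, fix in their complement arcs from $u_i$ to all the unused points among $w_1,\dots,w_g$. Take these to be disjoint except at $u_i$, where they have distinct directions. The $i$-th arc for $\sigma$ is the one ending at $w_{\sigma(i)}$.

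For each $\sigma$ the arcs lift to $g$ disjoint circles with connected complement. A diffeomorphism takes these to $b_1,\dots,b_g$, so the product $\Pi_\sigma$ of their projectors is non-zero. If $\sigma$ and $\tau$ first differ at $i$, their $i$-th circles meet once. Again the $\Pi_\sigma$ are pairwise orthogonal, contradicting Lemma 2.2(1). ◇

### 3.3. The induction

**Theorem 3.3.** *The statement $(V_j)$ holds for all $j$. For all $p,q\geq1$ with $p+q=n$ we have $eH\simeq\mathbf 1\simeq fH$, and $e$ maps $fH$ isomorphically onto $eH$.*

*Proof.* By A.3, $P_{p,q}$ is obtained from a disc by surgery on a trivial $(p-1)$-sphere, with complementary sphere $b$. So (2.1) and (2.2) show that
$$(V_p)\ \Longrightarrow\ fH\simeq\mathbf 1.\tag{3.2}$$

We know $(V_1)$. Assume $(V_p)$ for some $1\le p\le n-2$. By (3.2) and Lemma 2.1, $Z(S^p\times S^q)\ne0$. Proposition 3.1 gives $e\ne0$, and Proposition 3.2 then gives $ef\ne0$. As $fH\simeq\mathbf 1$, the projector $e$ is non-zero on $\operatorname{Hom}(\mathbf 1,H)=Z(S^p\times S^q)$. By Lemma 2.3, $(V_{p+1})$ holds. The remaining cases $j=0,n,n+1$ were treated in Section 2.3.

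Now (3.2) gives $fH\simeq\mathbf 1$ for all $p$ and $q$. Exchanging the two spheres gives $eH\simeq\mathbf 1$. By Proposition 3.2, the map $e:fH\to eH$ between these simple objects is non-zero. ◇

## 4. The extension theorem

We show that suitably scaled vacuum maps satisfy the relations between handles.

### 4.1. The relations

There are two kinds of relation. The first concerns a cancelling pair. For $0\le p\le n$ and $q=n-p$, let $D$ be the $n$-disc obtained by gluing $D^p\times D^q$ to $A_p$ along $S^{p-1}\times D^q_+$ and adding a collar. Let $x$ be the inclusion of $A_p$. After surgery on $x$, the piece $D^p\times D^q$ and the piece $D^p\times D^q_+\subset B_p$ form a framed $p$-sphere $y$. Cancelling the two handles gives a diffeomorphism $\varphi$ from $D$ to the result of both surgeries.

The second concerns the orientation of the attaching sphere. For $1\le j\le n$, let $\iota$ be the involution of $D^j\times D^{n+1-j}$ which is a reflection in each factor. It acts compatibly on $\Sigma_j$, $A_j$ and $B_j$. Hence it acts on $\operatorname{Hom}(Z(A_j),Z(B_j))$ by transport of structure.

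We quote the main theorem of [5], whose $n+1$ is our $n$.

**Theorem 4.1 (Haïoun).** *For any symmetric monoidal functor $Z$ on $\mathcal S_n$, evaluation on the standard handles is a bijection between extensions of $Z$ and families of morphisms $h_j:Z(A_j)\to Z(B_j)$, $0\le j\le n+1$, such that*

*(a) $h_{p+1}(y)\circ h_p(x)=Z(\varphi)$ for $0\le p\le n$;*

*(b) $\iota\cdot h_j=h_j$ for $1\le j\le n$.*

### 4.2. Verification

By Theorem 3.3, vacuum maps exist in every index.

**Lemma 4.2.** *The vacuum maps can be scaled so as to satisfy (a).*

*Proof.* We first show that $h_{p+1}(y)\circ h_p(x)\ne0$.

For $1\le p\le n-1$, surgery on $x$ turns $D$ into $P_{p,q}$, with $y=a$ and with complementary sphere $x'=b$. By (2.2), the image of $h_p(x)$ is $fH$ and the kernel of $h_{p+1}(y)$ is $\ker e$. The composite is non-zero by Theorem 3.3.

For $p=0$ and $p=n$, the intermediate manifold is $D^n\sqcup S^n$. The maps $h_0$ and $h_{n+1}$ are isomorphisms. Since the projector of a framed 0-sphere is the identity, $h_1(y)$ is injective and $h_n(x)$ is surjective. Again the composite is non-zero.

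As $Z(D)$ is simple, each composite is a non-zero multiple of $Z(\varphi)$. Fix $h_0$ and rescale $h_1,\dots,h_{n+1}$ in turn. ◇

**Lemma 4.3.** *Every vacuum map satisfies (b).*

*Proof.* The involution $\iota$ preserves the vacuum projectors, so $\iota\cdot h_j=\varepsilon_jh_j$ with $\varepsilon_j=\pm1$. Gluing on $\overline A_j$ or $\overline B_j$, we obtain from $h_j$ maps
$$Z(\overline A_j\cup A_j)\longrightarrow Z(S^n),\qquad Z(S^n)\longrightarrow Z(\overline B_j\cup B_j).$$
The involution $\iota$ acts on all these closed manifolds, and both maps commute with it up to the factor $\varepsilon_j$. On $S^n$ it is a rotation, and so acts trivially on $Z(S^n)$. By (2.2), $\varepsilon_j$ is therefore the eigenvalue of $\iota$ on the line which is the image of the vacuum projector, in either of the two doubles.

For $j=1$ we have $\overline A_1\cup A_1\cong S^n\sqcup S^n$, and $\iota$ interchanges the two components. It acts as the symmetry on the tensor square of a line, which is the identity. So $\varepsilon_1=1$.

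For $1\le p\le n-1$, both $\overline B_p\cup B_p$ and $\overline A_{p+1}\cup A_{p+1}$ are $S^p\times S^q$. In each case $\iota$ is a reflection in both factors, so the two involutions are isotopic. Let $\rho$ be their common action on $Z(S^p\times S^q)$. It has eigenvalue $\varepsilon_p$ on $\operatorname{im}f$ and $\varepsilon_{p+1}$ on $\operatorname{im}e$. But $\rho$ commutes with $e$, and by Theorem 3.3, $e$ maps the first line isomorphically onto the second. So $\varepsilon_{p+1}=\varepsilon_p$. ◇

We now drop the standing assumptions on $Z$.

**Theorem 4.4.** *An $n$-dimensional modular functor $Z$, $n\geq2$, has an extension if and only if it is non-degenerate. In that case the group of units $E(D^n)^\times$ acts simply transitively on the set of extensions.*

*If $Z$ is connected, $c\in k^\times$ acts by multiplying the value of a cobordism $W:M\to M'$ by $c^{\chi(W)-\chi(M)}$.*

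*Proof.* In $\mathcal S_n^+$, every 1-morphism $M$ has $\overline M$ as a left and right adjoint. The units and counits are obtained by bending $M\times I$. So if $Z$ has an extension, then
$$\operatorname{Hom}(Z(M),Z(M'))\simeq Z(\overline M\cup M')\tag{4.1}$$
whenever $\partial M=\partial M'$. Taking $M=M'=D^n$ shows that $Z$ is non-degenerate.

Conversely, let $Z$ be non-degenerate, with connected summands $Z_1,\dots,Z_s$. Lemmata 4.2 and 4.3 give maps $h_j^\nu$ for $Z_\nu$ that satisfy (a) and (b). Extend them by zero to maps $Z(A_j)\to Z(B_j)$. Then
$$h^\mu_{p+1}(y)\circ h^\nu_p(x)=\delta_{\mu\nu}\,Z(\varphi)\,\pi_\nu.\tag{4.2}$$
For $\mu=\nu$ this is (a) for $Z_\nu$. For $\mu\neq\nu$ it holds because the two handles meet a common component of the intermediate manifold, and $\pi_\mu\pi_\nu=0$. Hence the maps $h_j=\sum_\nu h_j^\nu$ satisfy (a) and (b), and Theorem 4.1 provides an extension.

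By (4.1), the space $\operatorname{Hom}(Z(A_j),Z(B_j))\simeq Z(S^n)$ has dimension $s$. So the $h_j^\nu$ form a basis of it. Any family of handle maps therefore has the form $\sum_\nu c_j^\nu h_j^\nu$, and satisfies (b). By (4.2), it satisfies (a) exactly when $c_j^\nu c_{j+1}^\nu=1$ for all $j$ and $\nu$.

Extensions thus correspond to the units $\sum_\nu c_0^\nu\pi_\nu$ of $E(D^n)$. In the connected case each $j$-handle is rescaled by $c^{(-1)^j}$, which gives the last statement. ◇

## 5. Orientation, mapping classes, and unitarity

We deduce some properties of non-degenerate modular functors. The first two statements make no reference to the extension.

### 5.1. Orientation and mapping classes

**Corollary 5.1.** *Let $Z$ be non-degenerate. For every cobordism $M$, the functor $Z(\overline M)$ is left and right adjoint to $Z(M)$. For closed $M$, the spaces $Z(\overline M)$ and $Z(M)$ are dual representations of the mapping class group.*

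*Proof.* Apply an extension to the adjunctions in $\mathcal S_n^+$. For closed $M$, the pairing given by $M\times I$ is invariant under diffeomorphisms of $M$. ◇

**Corollary 5.2.** *Let $Z$ be non-degenerate, and let $\phi$ be an orientation preserving diffeomorphism of a closed $n$-manifold $M$. Then $Z(\phi)$ depends only on the pseudo-isotopy class of $\phi$. Its trace depends only on the oriented diffeomorphism type of the mapping torus, and not on the fibration.*

*Proof.* Pseudo-isotopic diffeomorphisms define the same 2-morphism in $\mathcal S_n^+$. The trace is the value of an extension on the mapping torus. ◇

For example, a diffeomorphism of a closed simply connected 4-manifold $M$ that acts trivially on homology is pseudo-isotopic to the identity [9]. So in any non-degenerate 4-dimensional modular functor, the mapping class group acts on $Z(M)$ through its action on $H_2(M;\mathbb Z)$.

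**Corollary 5.3.** *Every non-degenerate 3-dimensional modular functor is the restriction of a 4-dimensional TFT. This TFT takes the same value on closed smooth 4-manifolds related by an orientation preserving homeomorphism.*

*Proof.* The first statement is Theorem 4.4. Reutter [14] proved the second for every symmetric monoidal functor from $\mathcal S_3^+$ to additive, idempotent complete linear categories. ◇

Thus a non-degenerate categorification of a 3-dimensional TFT, in the sense of Definition 1.1, always produces a 4-dimensional TFT, and never one that distinguishes exotic smooth structures on closed manifolds.

### 5.2. Unitarity

Let $k=\mathbb C$. Call $Z$ *unitary* if it takes values in $C^*$-categories and $*$-functors, and if diffeomorphisms and all structure 2-isomorphisms act unitarily. Call an extension *unitary* if $Z^+(\overline W)=Z^+(W)^*$ for every $W:M\to M'$, where $\overline W:M'\to M$ is the reversed cobordism.

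**Proposition 5.4.** *Let $Z$ be unitary, connected and non-degenerate. If $n$ is odd, $Z$ has a unitary extension. If $n$ is even, $Z^+(S^{n+1})$ is a non-zero real number independent of the extension, and a unitary extension exists if and only if this number is positive.*

*Proof.* Write $\chi_W=\chi(W)-\chi(M)$ and $\delta=(-1)^{n+1}$. Turning a handle decomposition upside down gives $\chi_{\overline W}=\delta\chi_W$.

If $Z^+$ is an extension, then so is $W\mapsto Z^+(\overline W)^*$. By Theorem 4.4 there is a number $c\in\mathbb C^\times$ with
$$Z^+(\overline W)^*=c^{\chi_W}Z^+(W).$$
Applying this twice gives $c\,\bar c^{\,\delta}=1$. Changing the extension by $\lambda\in\mathbb C^\times$ replaces $c$ by $c\,\bar\lambda^{\delta}/\lambda$. The extension is unitary exactly when $c=1$.

For odd $n$ we have $|c|=1$, and we choose $\lambda$ with $\lambda/\bar\lambda=c$. For even $n$, the number $c$ is real and is replaced by $c/|\lambda|^2$, so it can be made $1$ if and only if it is positive. Finally,
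$$Z^+(S^{n+1})=c\,\|Z^+(D^{n+1})\|^2,$$
and this value is independent of the extension because $\chi(S^{n+1})=0$. ◇

## Appendix: Framed spheres

We collect the standard facts from differential topology used above. A general reference, also for handle cancellation, is [8]. The manifold $P=P_{p,q}$ and its spheres $a,b$ are as in Section 3.

**A.1.** In the interior of a connected manifold of dimension at least two, any two ordered families of $g$ disjoint, orientation preserving embeddings of a disc of full dimension differ by an ambient isotopy fixed near the boundary. This is the disc theorem. In particular, replacing any $g$ disjoint discs in $D^n$ by manifolds $M_1,\dots,M_g$ gives $M_1\star\dots\star M_g$, up to a diffeomorphism which is the identity on the boundary and on each $M_i$.

**A.2.** Let a framed $p$-sphere $x$ and a framed $q$-sphere $y$ in an $n$-manifold meet once. Then any neighbourhood of their union contains an orientation preserving embedding of $P$ taking $a,b$ to $x,y$, up to isotopy and orthogonal reparametrization.

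Indeed, by uniqueness of tubular neighbourhoods, the two framings can be made to agree with one product chart $D^p\times D^q$ at the intersection point. They then combine to an embedding of $a\cup b$, of which $P$ is a regular neighbourhood. A reflection of $P$ preserving $a$ and $b$ corrects the orientation if necessary.

**A.3.** Surgery on $b$ turns $S^p\times S^q$ into
$$(D^p_-\times S^q)\cup(S^{p-1}\times D^{q+1}),$$
which is the standard decomposition of $S^n$. By A.1, surgery on $b$ therefore turns $P$ into a disc in which the complementary sphere is trivial. Conversely, surgery on a trivial $(p-1)$-sphere in a disc gives $P$, with complementary sphere $b$. The same holds for $a$, with $p$ and $q$ exchanged.

**A.4.** A *tube sum* of two disjoint $q$-spheres is obtained by deleting a small disc from each and joining them by a tube $I\times S^{q-1}$ along an arc. An isotopy makes the tube as thin as desired. If both spheres have trivial normal bundle, so does the tube sum, since its normal bundle is the connected sum of theirs.

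## References

[1] B. Bartlett, C. Douglas, C. Schommer-Pries, J. Vicary, Modular categories as representations of the 3-dimensional bordism 2-category, arXiv:1509.06811.

[2] L. Crane, I. Frenkel, Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases, J. Math. Phys. 35 (1994), 5136–5154.

[3] P. Etingof, D. Penneys, Rigidity of non-negligible objects of moderate growth in braided categories, arXiv:2412.17681.

[4] D. Freed, M. Hopkins, Reflection positivity and invertible topological phases, arXiv:1604.06527.

[5] B. Haïoun, Defining extended TQFTs via handle attachments, arXiv:2412.14649.

[6] L. Kong, X.-G. Wen, Braided fusion categories, gravitational anomalies, and the mathematical framework for topological orders in any dimensions, arXiv:1405.5858.

[7] M. Kontsevich, Rational conformal field theories and invariants of 3-dimensional manifolds, Marseille preprint CPT-88/P.2189.

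[8] A. Kosinski, Differential Manifolds, Academic Press, 1993.

[9] M. Kreck, Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds, Springer LNM 763 (1979), 643–663.

[10] G. Lim, All once-extended 3D TQFTs are Reshetikhin–Turaev theories, arXiv:2608.26068.

[11] J. Lurie, On the classification of topological field theories, Current Developments in Mathematics 2008, 129–280.

[12] L. Müller, C. Schweigert, L. Woike, Y. Yang, The Lyubashenko modular functor for Drinfeld centers via non-semisimple string-nets, arXiv:2312.14010.

[13] C. Negron, 3-dimensional TQFTs from derived categories of quantum group representations, arXiv:2608.10285.

[14] D. Reutter, Semisimple 4-dimensional topological field theories cannot detect exotic smooth structure, arXiv:2001.02288.

[15] D. Reutter, C. Schommer-Pries, Semisimple field theories detect stable diffeomorphism, arXiv:2206.10031.

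[16] S. Sawin, Direct sum decompositions and indecomposable TQFTs, J. Math. Phys. 36 (1995), 6673–6680.

[17] U. Tillmann, $\mathcal S$-structures for $k$-linear categories and the definition of a modular functor, J. London Math. Soc. 58 (1998), 208–228.

[18] K. Walker, On Witten's 3-manifold invariants, preprint, 1991.

[19] K. Walker, TQFTs, notes, 2006.

[20] G. Wesley, Unitary TQFTs, unitary disk-like $n$-categories, and higher Hilbert spaces, arXiv:2609.19713.
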